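# The local Langlands correspondence for split metaplectic groups: all real representations and all p-adic principal series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weissman attached an L-group to a metaplectic cover of a split reductive group over a local field. He conjectured a finite-to-one parameterization of the irreducible genuine representations by parameters in this L-group, and proved it for tori. We prove the conjecture over $\mathbb R$ for every split group and determine the image. Over a $p$-adic field we prove it for all irreducible subquotients of principal series, with no condition on $p$, the degree of the cover, or the ramification.

## 1. Introduction

Let $F$ be $\mathbb R$ or a finite extension of $\mathbb Q_p$. Let $G\supset B\supset T$ be the $F$-points of a split connected reductive group, a Borel subgroup and a split maximal torus. Let
$$1\to\mu_n\to\tilde G\to G\to1$$
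be any Brylinski–Deligne cover [BD], where $n$ divides $\#\mu(F)$. Fix an embedding $\mu_n\subset\mathbb C^\times$. All representations of covers are genuine.

### Previous results

Weissman [W2] constructed the L-group, conjectured the parameterization, and proved it for $G=T$. Gan–Gao [GG] and Weissman [W3] corrected and extended the L-group, and parameterized the unramified representations. For $\mathrm{Mp}_{2r}$ the correspondence comes from theta lifting [AB, GS]. The strongest further results that I know are these.

* **Over $\mathbb R$**, Weissman [W3] parameterized the discrete series of double covers of quasi-split semisimple groups. He lists the completion of the real correspondence as an open problem.
* **For $p\nmid n$**, the Iwahori–Hecke algebra isomorphisms of Savin [Sa] and McNamara [Mc] give parameters for Iwahori-spherical representations; see [GW]. Wang [Wg] described types and Hecke algebras for tame genuine principal series.
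* **Without tameness**, there are results for particular families, including blocks of wild double covers [KT] and endomorphism algebras for covers of classical groups [HW].
* **In complementary directions**, Shi–Zhao [SZ] treat covers of nonsplit tori, and Le–Zhao [LZ] construct depth-zero supercuspidal packets for tame covers.

### New results

Write $X,Y,\Phi,W$ for the characters, cocharacters, roots and Weyl group of $T$, and $\hat G$ for the metaplectic dual group. For an irreducible representation $\sigma$ of $\tilde T$, let $I(\sigma)$ be the normalized principal series and $\varphi_\sigma$ the parameter given by [W2]. For $\lambda\in X_{\mathbb C}$ put $\sigma_\lambda=\sigma\otimes|\cdot|^\lambda$.

Let $\Pi(\tilde G)$ be the set of classes of irreducible subquotients of all the $I(\sigma)$. **For $F=\mathbb R$ this is the whole genuine admissible dual**, by the subquotient theorem. Let $\operatorname{Par}(\tilde G)$ be the set of classes of Weil–Deligne parameters $(\varphi,N)$. Section 2 defines the remaining terms.

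**Theorem A.** There is a unique family of maps $\mathcal L:\Pi(\tilde M)\to\operatorname{Par}(\tilde M)$, indexed by the standard Levi subgroups $M$ of $G$, with the following properties.

1. The representation $\pi$ and the parameter $\mathcal L(\pi)$ have the same core character. For $F=\mathbb R$ they have the same infinitesimal character. For $p$-adic $F$, if $\pi$ is a subquotient of $I(\sigma)$, then the Weil part of $\mathcal L(\pi)$ is conjugate to $\varphi_\sigma$.
2. The representation $\pi$ is tempered if and only if $\mathcal L(\pi)$ is tempered. It is essentially square-integrable if and only if $\mathcal L(\pi)$ is discrete.
3. Let $\pi_0$ be a tempered representation of a standard Levi subgroup. If $\pi$ is a constituent of $\operatorname{Ind}\pi_0$, then $\mathcal L(\pi)=\mathcal L(\pi_0)$. If $\pi$ is the Langlands quotient of a standard module $\operatorname{Ind}(\pi_0\otimes|\cdot|^\mu)$, then $\mathcal L(\pi)=\mathcal L(\pi_0)|\cdot|^\mu$.

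These maps have finite fibres, and $\mathcal L(\sigma)=\varphi_\sigma$ for $M=T$. Their images are as follows.

4. For $F=\mathbb R$, factor a parameter through a discrete parameter of a Levi subgroup. It lies in the image if and only if the explicit number (3.2), computed for that discrete parameter, is nonzero. This number is the size of the discrete packet.
5. For $p$-adic $F$, the image consists of all $(\varphi,N)$ such that $\varphi$ is conjugate to some $\varphi_\sigma$.

The $p$-adic case rests on a categorical statement. Let $\tau$ be an irreducible unitary representation of $\tilde T$, and put $H=Z_{\hat G}(\varphi_\tau)^\circ$. The stabilizer of $\tau$ in $W$ is $W_\tau=W(H)\rtimes\Gamma$, where $\Gamma$ preserves the positive roots of $H$.

For a 2-cocycle $c$ on $\Gamma$, let $\mathbb H_{\tau,c}$ be the twisted graded Hecke algebra. It is generated by $\mathbb C[X_{\mathbb C}]$ and the twisted group algebra $\mathbb C[W_\tau,c]$, with relations
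$$t_{s_b}f-s_b(f)t_{s_b}=\frac{f-s_b(f)}{b},\qquad t_\gamma f=\gamma(f)t_\gamma .$$
Here $\gamma\in\Gamma$, and $b$ runs over the simple roots of $H$, viewed as linear functions on $X_{\mathbb C}$.

**Theorem B.** Let $F$ be $p$-adic. For each $\tau$ there is a cocycle $c$ such that, for every $\nu\in X_{\mathbb R}$, the following categories are equivalent:

* finite-length representations of $\tilde G$ all of whose composition factors occur in $I(\tau_\nu)$;
* finite-dimensional right $\mathbb H_{\tau,c}$-modules with generalized central character $W_\tau\nu$.

Irreducible tempered representations correspond to simple tempered modules. The class of $c$ can be nontrivial.

Both theorems allow $p\mid n$, $p=2$ and arbitrary depth. They do not cover $p$-adic representations whose cuspidal support lies on a Levi subgroup larger than $T$.

The real argument follows Langlands [La], and uses the idea of Adams–Vogan [AV] that infinitesimal and central data characterize a discrete parameter. Its main point is a sign identity which shows that the required parameter exists in the twisted L-group. The $p$-adic argument adapts Bernstein's projective generators, as used by Heiermann and Solleveld (see [HW, So]), and Lusztig's reduction theorem [L1]. It uses no types, which is why tameness is unnecessary.

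## 2. The L-group and its parameters

### 2.1. The cover

Let $Q$ be the $W$-invariant quadratic form on $Y$ attached to the cover, and $B_Q$ its bilinear form. Put
$$Y^\sharp=\{y:B_Q(y,Y)\subset n\mathbb Z\},\qquad n_\alpha=\frac n{\gcd(n,Q(\alpha^\vee))},\qquad \hat\alpha=n_\alpha\alpha^\vee,\qquad \alpha^\sharp=\frac{\alpha}{n_\alpha}.$$
Let $X^\sharp$ be the lattice dual to $Y^\sharp$. The group $\hat G$ has maximal torus $\hat T=\operatorname{Hom}(Y^\sharp,\mathbb C^\times)$, roots $\hat\alpha$ and coroots $\alpha^\sharp$. Thus $\operatorname{Lie}\hat T=X_{\mathbb C}$.

Fix a Chevalley system. Its root subgroups lift uniquely to homomorphisms $u_\alpha:F\to\tilde G$, and these lifts are compatible with conjugation. Set
$$w_\alpha(a)=u_\alpha(a)u_{-\alpha}(-a^{-1})u_\alpha(a),\qquad w_\alpha=w_\alpha(1),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha^{-1}.$$
Write $(a,b)$ for the $n$-th Hilbert symbol. The standard relations [BD, GG] are
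$$h_\alpha(a)h_\alpha(b)=(a,b)^{Q(\alpha^\vee)}h_\alpha(ab),\qquad [y(a),y'(b)]=(a,b)^{B_Q(y,y')},\tag{2.1}$$
where the bracket is the commutator of lifts. For $t\in\tilde T$ we have $t^{-1}w_\alpha t=w_\alpha(\alpha(t)^{-1})$, and therefore
$$w_\alpha tw_\alpha^{-1}=t\,h_\alpha(\alpha(t)^{-1}).\tag{2.2}$$

### 2.2. A model of the L-group

For $a\in F^\times$ let
$$D_a=\{(y,t)\in Y^\sharp\times\tilde T:\ t\text{ lifts }y(a)\}.$$
By (2.1) these $t$ are central in $\tilde T$. So $D_a$ is an abelian extension of $Y^\sharp$ by $\mu_n$. Let $E_a$ be its set of genuine characters. The rule
$$(\xi\xi')(y,tt')=\xi(y,t)\,\xi'(y,t')$$
makes $E=\bigsqcup_aE_a$ an abelian extension of $F^\times$ by $E_1=\hat T$. We topologize it using local sections of $\tilde T\to T$.

Extend each root $\hat\alpha$ to a character of $E$ by
$$\hat\alpha(\xi)=\xi\big(\hat\alpha,h_\alpha(a^{n_\alpha})\big)\qquad(\xi\in E_a).$$
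The Weyl group acts on $D_a$ by conjugation, and hence on $E$. By (2.2),
$$s_\alpha(y,t)=(y,t)\,\big(\hat\alpha,h_\alpha(a^{n_\alpha})\big)^{-\langle\alpha^\sharp,y\rangle},\qquad s_\alpha\xi=\xi\cdot\alpha^\sharp(\hat\alpha(\xi))^{-1}.\tag{2.3}$$

A representative of $w\in W$ conjugates $h_\alpha(x)$ to $h_{w\alpha}(bx)h_{w\alpha}(b)^{-1}$ for some $b$. This equals $h_{w\alpha}(x)$ when $x$ is an $n_\alpha$-th power. Hence $\widehat{w\alpha}(w\xi)=\hat\alpha(\xi)$.

Let $E^Z\subset E$ be the common kernel of the simple $\hat\alpha$. It is an extension of $F^\times$ by $Z(\hat G)$. By (2.3) it is fixed pointwise by $W$, so every $\hat\alpha$ is trivial on it. Define
$${}^LG=(\hat G\times E^Z)/Z(\hat G),$$
with $Z(\hat G)$ embedded antidiagonally. This group contains $E=\hat TE^Z$. The group $E$ acts on the root spaces by the characters $\hat\alpha$, and $N_{\hat G}(\hat T)$ acts on $E$ through (2.3). The same construction for a Levi subgroup gives ${}^LM=\hat ME^Z\subset{}^LG$.

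**Comparison with Weissman's L-group.** Incarnate the cover by a fair bisector $C$ and a homomorphism $\boldsymbol\eta$, as in [W2, §2]. This gives lifts $\tilde y(a)$ of $y(a)$. Put $f(y)=\xi(y,\tilde y(a))$. The relations in [W2, §2.2] identify $E_a$ with the set of functions satisfying
$$f(y+y')=f(y)f(y')(a,a)^{C(y,y')}.$$
The product $E_a\times E_b\to E_{ab}$ becomes pointwise multiplication twisted by the sign $(a,b)^{Q(y)}$. These are the two twists of [W2].

For simple $\alpha$, the same relations and [GG, §2] give
$$h_\alpha(a^{n_\alpha})=\widetilde{\hat\alpha}(a)\,(\boldsymbol\eta(\alpha^\vee),a)^{n_\alpha}.$$
So $E^Z$ is defined by $f(\hat\alpha)(\boldsymbol\eta(\alpha^\vee),a)^{n_\alpha}=1$. This is the Baer sum $E_1+E_2$ of [GG], which gives the L-group of [W3] by [W4].

If $\boldsymbol\eta=1$, fairness shows that each $f\in E^Z$ descends to $Y^\sharp/\sum\mathbb Z\hat\alpha$, the group which grades $\mathcal O(\hat G)$. A pair $(g,f)$ then defines the point $\phi\mapsto f(\deg\phi)\phi(g)$ of the double-twisted Hopf algebra of [W2]. This identifies the two L-groups after pullback to the Weil group. If $\boldsymbol\eta\ne1$, the original definition needs the correction made in [GG, W3], and we use the corrected one.

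### 2.3. Parameters

A *parameter* is a pair $(\varphi,N)$, taken up to $\hat G$-conjugacy. Here $\varphi:\mathcal W_F\to{}^LG$ is a continuous homomorphism with semisimple values which lifts the reciprocity map $\mathcal W_F\to F^\times$. The element $N\in\operatorname{Lie}\hat G$ is nilpotent and satisfies $\operatorname{Ad}\varphi(x)N=|x|N$. Over $\mathbb R$ we take $N=0$.

Call $\varphi$ *bounded* if its image is relatively compact modulo the subgroup of unitary characters in $E^Z$. A parameter is *tempered* if $\varphi=\varphi_b|\cdot|^{h/2}$, where $\varphi_b$ is bounded and centralizes an $\mathfrak{sl}_2$-triple $(N,h,N^-)$, possibly zero. It is *discrete* if no noncentral torus of $\hat G$ centralizes it.

Put $Y^c=Y^\sharp\cap Y^W$. This is the group of characters of $\hat G$. If $(y,t)\in D_a$ and $y\in Y^c$, then $t$ is central in $\tilde G$. The *core character* of an irreducible representation $\pi$, a notion from [W3], is the family of scalars $\pi(t)$. The core character of $\varphi$ is the family $y(g)\xi(y,t)$, where $\varphi(x)=g\xi$ lies over $a$, with $g\in\hat G$ and $\xi\in E^Z$.

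The parameter of an irreducible representation $\sigma$ of $\tilde T$ is
$$\varphi_\sigma(a)(y,t)=\sigma(t).$$
The elements $t$ that occur here generate $Z(\tilde T)$, and irreducible representations of $\tilde T$ correspond bijectively to genuine characters of $Z(\tilde T)$ [W1]. So $\sigma\mapsto\varphi_\sigma$ is injective. It is $W$-equivariant, and $\varphi_{\sigma_\lambda}=\varphi_\sigma|\cdot|^\lambda$.

Two $E$-valued parameters that are $\hat G$-conjugate are $W$-conjugate, because maximal tori in the centralizer of a parameter are conjugate. Hence the class of $\varphi_\sigma$ determines the orbit $W\sigma$.

### 2.4. Reduction to tempered representations

The Langlands classification holds for $\tilde G$ ([Wa] over $\mathbb R$, [BJ] otherwise). It says that irreducible representations correspond bijectively to triples $(M,\pi_0,\mu)$. Here $M$ is a standard Levi subgroup, $\pi_0$ is irreducible and tempered, and $\mu\in X_{\mathbb R}$ is dominant and vanishes on exactly the coroots of $M$. The Langlands quotient lies in $\Pi(\tilde G)$ exactly when $\pi_0\in\Pi(\tilde M)$. For $p$-adic $F$ this follows from uniqueness of cuspidal support.

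Polar decomposition likewise writes every parameter uniquely as a tempered parameter of a standard $M$ times $|\cdot|^\mu$, with $\mu$ as above [La, SiZ]. The central factor $E^Z$ does not affect this, since it is the product of its unitary subgroup and the hyperbolic part of $Z(\hat G)$.

To prove existence and uniqueness in Theorem A, it therefore suffices to show that there is a unique assignment of tempered parameters to tempered representations which satisfies (1), matches square-integrable representations with discrete parameters, and satisfies the first half of (3). The second half of (3) then defines $\mathcal L$ in general. Properties (1) and (2) persist, because normalized induction preserves core characters, infinitesimal characters and cuspidal supports.

## 3. The real case

Here $n\le2$, and $\tilde G$ belongs to Harish-Chandra's class. We use the following results [HC, Wa, Wo].

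**(R1)** Only finitely many irreducible representations have a given infinitesimal character.

**(R2)** The irreducible tempered representations are the constituents of the representations $\operatorname{Ind}_{\tilde M}^{\tilde G}\delta$, with $\delta$ square-integrable modulo the centre. A constituent determines $(M,\delta)$ up to conjugacy.

**(R3)** Essentially square-integrable representations exist only if $G$ has an elliptic Cartan subgroup $S$. They correspond bijectively to the orbits of $W_{\mathbb R}=N_G(S)/S$ on pairs $(\lambda,\vartheta)$. Here $\lambda\in\mathfrak s_{\mathbb C}^*$ is regular, and $\vartheta$ is an irreducible representation of $\tilde S$ with differential $\lambda-\rho_\lambda$, where $\rho_\lambda$ is half the sum of the roots positive for $\lambda$. The representation has infinitesimal character $\lambda$, and $Z(\tilde G)$ acts on it as on $\vartheta$.

Let $\exp$ be the exponential map of $\tilde G$. For $a>0$, define $\xi_a\in E_a$ by $\xi_a(y,\exp(y\log a))=1$. Since $h_\alpha(a)=\exp(\alpha^\vee\log a)$, this is a splitting of $E^Z$ over $\mathbb R_{>0}$.

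Write $\mathcal W_{\mathbb R}=\mathbb C^\times\cup j\mathbb C^\times$. After conjugation, every parameter satisfies
$$\varphi(z)=z^\lambda\bar z^{\lambda'}\xi_{z\bar z}\qquad(z\in\mathbb C^\times),$$
with $\lambda,\lambda'\in X_{\mathbb C}$ and $\lambda-\lambda'\in X^\sharp$. Its *infinitesimal character* is $W\lambda$.

### 3.1. A parity lemma

The split group $G$ has an elliptic Cartan subgroup exactly when the longest element $w_0$ acts by $-1$ on $\Phi$. Assume this for now. Choose strongly orthogonal roots $\beta_1,\dots,\beta_r$ with $w_0=\prod s_{\beta_i}$, and write $n_i=n_{\beta_i}$. Put $2\rho=\sum_{\alpha>0}\alpha$ and $2\rho^\sharp=\sum_{\alpha>0}\alpha^\sharp$.

**Lemma 3.1.** We have $2\rho-2\rho^\sharp\equiv\sum_{n_i=2}\beta_i^\sharp\pmod{2X^\sharp}$.

*Proof.* The left side is the sum of $\alpha/2$ over the positive roots with $n_\alpha=2$. Each such $\alpha$ lies in $2X^\sharp$, so we may change the sign of any term. We must show that the terms with $\alpha\ne\pm\beta_i$ sum to an element of $2X^\sharp$. It suffices to consider one irreducible component of $\Phi$ that contains a root with $n_\alpha=2$.

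In type $G_2$, all roots then have $n_\alpha=2$. With $\beta_1$ short, the remaining roots up to sign are $(\beta_2\pm\beta_1)/2$ and $(\beta_2\pm3\beta_1)/2$. Half their sum is $\beta_2\in2X^\sharp$.

In the other types, the roots with $n_\alpha=2$ are exactly the long ones, since $Q$ is proportional to the invariant form. (In simply laced types all roots count as long.) For a long root $\alpha\ne\pm\beta_i$ we have
$$\alpha=\tfrac12\sum_i\langle\alpha,\beta_i^\vee\rangle\beta_i,\qquad 4=\sum_i\langle\alpha,\beta_i^\vee\rangle\langle\beta_i,\alpha^\vee\rangle .$$
A nonzero term of the last sum is $1$ if $\beta_i$ is long and $2$ if $\beta_i$ is short. The case $2+2$ would give $\alpha=\pm\beta_i\pm\beta_k$, contrary to strong orthogonality. So there are $s\ge3$ nonzero terms, and one of them belongs to a long root $\beta_k$.

The orbit of $\alpha$ under the group generated by the $s_{\beta_i}$ consists of all $2^s$ sign changes. Choose representatives modulo $\pm1$ in which $\beta_k$ has coefficient $+\frac12$. Half their sum is $2^{s-3}\beta_k\in2X^\sharp$. Summing over the orbits proves the lemma. ∎

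Let $Z_i=u_{\beta_i}'(0)-u_{-\beta_i}'(0)$. Take for $S$ the Cartan subgroup whose Lie algebra $\mathfrak s$ is spanned by the $Z_i$ and the centre of $\operatorname{Lie}G$. Cayley transforms identify $\mathfrak s_{\mathbb C}$ with $Y_{\mathbb C}$, fixing the centre and sending $Z_k$ to $i\beta_k^\vee$.

The identity
$$\exp(\theta Z_k)=u_{\beta_k}(\tan\tfrac\theta2)\,u_{-\beta_k}(-\sin\theta)\,u_{\beta_k}(\tan\tfrac\theta2)\qquad(0\le\theta\le\tfrac\pi2)$$
holds in $\mathrm{SL}_2(\mathbb R)$, and hence in $\tilde G$ by continuity. Thus $\exp(\pi Z_k)=w_{\beta_k}^2=h_{\beta_k}(-1)^{-1}$. For $y\in Y$ we have $y-w_0y=\sum\langle\beta_k,y\rangle\beta_k^\vee$, so
$$\kappa(y):=\exp\big(\pi i(y-w_0y)\big)=\prod_kh_{\beta_k}(-1)^{-\langle\beta_k,y\rangle}.$$
This element lifts $(y+w_0y)(-1)$.

Put
$$D^c=\{(u,t)\in D_{-1}:u\in Y^c\},\qquad Y'=\{y\in Y:y+w_0y\in Y^\sharp\}\supset Y^\sharp .$$
The part of a core character over $a>0$ is determined by the infinitesimal character $\lambda$. The rest is determined by a genuine character $\omega$ of $D^c$. For $y\in Y'$ consider the condition
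$$\omega\big(y+w_0y,\kappa(y)\big)=e^{\pi i\langle\lambda-\rho,\;y-w_0y\rangle}.\tag{3.1}$$
We will show that parameters require (3.1) on $Y^\sharp$, while representations require it on the larger lattice $Y'$.

### 3.2. Discrete parameters and discrete series

**Proposition 3.2.** Discrete parameters exist only if $w_0=-1$ on $\Phi$. In that case, a discrete parameter with invariants $(W\lambda,\omega)$ exists if and only if $\lambda$ is regular and (3.1) holds for all $y\in Y^\sharp$. It is unique up to conjugacy, and it is bounded exactly when $\lambda+w_0\lambda$ is imaginary.

*Proof.* Let $\varphi$ be discrete, and let $L$ be the centralizer of $\varphi(\mathbb C^\times)$, a Levi subgroup of $\hat G$. The element $\varphi(j)$ acts on $L$ as an involution, so it preserves a Borel pair of $L$. After conjugation the torus of this pair is $\hat T$, and $\varphi(j)$ acts on it by an involution $w\in W$.

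The group $\hat T^w$ centralizes $\varphi$. So discreteness forces $w=-1$ on $\Phi$, and $w=w_0$. Since $w$ preserves a positive system of $L$, we get $L=\hat T$. Therefore
$$\varphi(z)=z^\lambda\bar z^{w_0\lambda}\xi_{z\bar z},\qquad\varphi(j)=\xi n_0,$$
where $\lambda$ is regular, $\xi\in E_{-1}$, and $n_0\in\hat G_{\rm der}$ is the Tits lift of $w_0$. Conversely, such data define a parameter exactly when
$$\lambda-w_0\lambda\in X^\sharp,\qquad(\xi n_0)^2=(\lambda-w_0\lambda)(-1).\tag{$*$}$$
The centralizer is then $\hat T^{w_0}$, so the parameter is discrete. The boundedness criterion is clear from the formula for $\varphi(z)$.

Since $w_0$ is central in $W$, conjugation lets us replace $\lambda$ by any element of $W\lambda$. The core character is $\omega=\xi|_{D^c}$. Every $\omega$ extends to some $\xi$, and two extensions differ by an element of the torus $\hat T\cap\hat G_{\rm der}$. Such an element has the form $s^2=s\,w_0(s)^{-1}$, so the two parameters are conjugate by $s$. This proves uniqueness.

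It remains to compute $(\xi n_0)^2=\xi\cdot w_0\xi\cdot n_0^2\in\hat T$. The Tits lift satisfies $n_0^2=(2\rho^\sharp)(-1)$. Let $(y,t)\in D_{-1}$ and put $k_i=\langle\beta_i^\sharp,y\rangle$. By (2.3),
$$(y,t)\cdot w_0(y,t^{-1})=\Big(y+w_0y,\ \prod_{n_i=1}h_{\beta_i}(-1)^{-k_i}\Big).$$
By (2.1), $h_{\beta_i}(-1)^2=(-1)^{n_i-1}$. Hence
$$\kappa(y)=\prod_{n_i=1}h_{\beta_i}(-1)^{-k_i}\prod_{n_i=2}(-1)^{k_i},\qquad\kappa(y)^2=1 .$$
The value of $(\xi n_0)^2$ on $y$ is therefore
$$\omega(y+w_0y,\kappa(y))\,(-1)^{\langle2\rho^\sharp,y\rangle+\sum_{n_i=2}k_i}=\omega(y+w_0y,\kappa(y))\,(-1)^{\langle2\rho,y\rangle},$$
by Lemma 3.1. Since $\langle2\rho,y\rangle=\langle\rho,y-w_0y\rangle$, the second equation in $(*)$ is (3.1) on $Y^\sharp$.

Finally, (3.1) on $Y^\sharp$ implies the first condition in $(*)$. Applied to $u\in Y^c$, it gives $\omega(2u,1)=1$. Taking $u=y+w_0y$ and using $\kappa(y)^2=1$, we see that the left side of (3.1) is $\pm1$. Hence $\langle\lambda,y-w_0y\rangle\in\mathbb Z$. ∎

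**Proposition 3.3.** Let $\lambda$ be regular, and put $Y^\flat=\{u\in Y^W:B_Q(u,Y^W)\subset n\mathbb Z\}$. The number of essentially square-integrable representations with invariants $(W\lambda,\omega)$ is
$$\frac{[\,Y^\flat:Y^c+(1+w_0)Y\,]}{|W_{\mathbb R}|}\cdot\#\{\lambda'\in W\lambda:\ (\lambda',\omega)\text{ satisfies (3.1) for all }y\in Y'\}.\tag{3.2}$$

*Proof.* We count the pairs $(\lambda',\vartheta)$ of (R3). The difference $\rho_{\lambda'}-\rho$ is a sum of roots, so it defines a character of $S$ trivial on the centre of $G$. We may therefore count the $\vartheta$ with differential $\lambda'-\rho$ and core character $\omega$.

Let $A$ be the image of the homomorphism
$$D^c\times\mathfrak s\to\tilde S,\qquad (u,t,Z)\mapsto t\exp(-Z).$$
It is central and of finite index in $\tilde S$. In the complex torus $Y\otimes\mathbb C^\times$, the equation $\exp Z=u(-1)$ says that $Z+\pi iu=2\pi iy$ for some $y\in Y$. For $Z\in\mathfrak s$ this means $u=y+w_0y$ and $Z=\pi i(y-w_0y)$. So the kernel consists of the triples
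$$\big(y+w_0y,\ \kappa(y),\ \pi i(y-w_0y)\big),\qquad y\in Y'.$$
Thus $\omega$ and $e^{\lambda'-\rho}$ define a character of $A$ exactly when (3.1) holds on $Y'$. In that case the Stone–von Neumann theorem gives $[Z(\tilde S):A]$ choices of $\vartheta$.

The map $u\mapsto u(-1)$ identifies $\pi_0(S)$ with $Y^W/(1+w_0)Y$. By (2.1), the image of $Z(\tilde S)$ in this group is $Y^\flat/(1+w_0)Y$. The image of $A$ is that of $Y^c$. This gives the index in (3.2). Finally, $W_{\mathbb R}$ acts freely on the pairs, because $\lambda$ is regular. ∎

### 3.3. Proof of Theorem A over $\mathbb R$

Let $\delta$ be an essentially square-integrable representation of $\tilde M$. By Proposition 3.3, its invariants satisfy (3.1) on $Y'$, and hence on $Y^\sharp$. By Proposition 3.2 there is exactly one discrete parameter $\mathcal L(\delta)$ with the same invariants. It is bounded exactly when $\delta$ has unitary central character. By uniqueness, the assignment $(M,\delta)\mapsto\mathcal L(\delta)$ is $W$-equivariant.

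If $\pi$ is a tempered constituent of $\operatorname{Ind}\delta$ as in (R2), put $\mathcal L(\pi)=\mathcal L(\delta)$. This is well defined by (R2) and equivariance. It is discrete exactly when $M=G$, and it satisfies the first half of (3) by induction in stages. Every step was forced by (1)–(3), so §2.4 gives existence and uniqueness. The fibres are finite by (R1).

For (4), let $\varphi$ be discrete in ${}^LM$. Then $Z(\hat M)^\circ$ is a maximal torus of $Z_{\hat G}(\varphi)$. So the pair $(M,\varphi)$ is determined up to conjugacy by the $\hat G$-class of $\varphi$. If this class is $\mathcal L(\pi)$, the construction and equivariance show that $\varphi=\mathcal L(\delta)$ for an essentially square-integrable $\delta$.

Conversely, suppose $\varphi=\mathcal L(\delta)$, and write $\delta=\delta_0\otimes|\cdot|^\mu$ with $\delta_0$ unitary. Conjugate so that $\mu$ is dominant and $M$ is standard in the Levi subgroup $M'$ defined by $\mu$. Choose a constituent $\pi_0$ of $\operatorname{Ind}_{\tilde M}^{\tilde M'}\delta_0$. The Langlands quotient attached to $(M',\pi_0,\mu)$ has parameter $\varphi$. Proposition 3.3 now gives (4). ∎

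**Examples.** For $\mathrm{Mp}_{2r}(\mathbb R)$ we have $Y^\sharp=Y$. So every parameter occurs, and each discrete packet has $|W|/|W_{\mathbb R}|=2^r$ elements, as in [AB].

For the nonlinear double cover of split $E_8$, the discrete parameters are the regular orbits $W\lambda\subset\frac12X$. Here $\kappa$ is a nontrivial character of $Y/2Y$ fixed by $W_{\mathbb R}=W(D_8)$, a subgroup of index $135$. The nonzero $W$-orbits in $X/2X$ have sizes $120$ and $135$. So the packet is a singleton if $2\lambda$ lies in the orbit of size $135$, and is empty otherwise.

## 4. Rank one over a p-adic field

From now on $F$ is $p$-adic, with integers $\mathfrak o$, uniformizer $\varpi$ and residue field of order $q$. We use the following standard results for finite central covers [BJ, FP, KS].

**(P1)** Normalized induction from $\tilde B$ is left adjoint to the exact normalized Jacquet functor $r_{\bar B}$ for the opposite Borel subgroup.

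**(P2)** The representation $I(\sigma)$ has finite length, and its composition factors depend only on $W\sigma$. Each of them has nonzero $r_{\bar B}$. The composition factors of $r_{\bar B}I(\sigma)$ are the $w\sigma$, one for each $w\in W$.

**(P3)** Let $\mathcal C\subset Y_{\mathbb R}$ be the closed dominant chamber. A representation $\pi\in\Pi(\tilde G)$ is tempered if and only if all real exponents of $r_{\bar B}\pi$ are $\le0$ on $\mathcal C$. It is square-integrable modulo the centre if and only if they are in addition negative on the noncentral elements of $\mathcal C$.

For a root $\alpha$ put
$$\chi_{\sigma,\alpha}(a)=\sigma(h_\alpha(a^{n_\alpha}))=\hat\alpha(\varphi_\sigma(a)),\qquad c_\alpha(\sigma)=\frac{L(0,\chi_{\sigma,\alpha})}{L(1,\chi_{\sigma,\alpha})}.$$
Fix a simple root $\alpha$. Abbreviate $s=s_\alpha$, $m=n_\alpha$, $w=w_\alpha$, $h=h_\alpha$, $u=u_\alpha$ and $v=u_{-\alpha}$. Give $\mathfrak o$ volume $1$, and put $d^\times t=dt/|t|$. Define $J:I(\sigma)\to I(s\sigma)$ and $J':I(s\sigma)\to I(\sigma)$ by meromorphic continuation of
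$$Jf(g)=\int_Ff(w^{-1}u(a)g)\,da,\qquad J'f'(g)=\int_Ff'(wu(a)g)\,da .$$

**Lemma 4.1.** Let $\sigma=\tau_\lambda$ with $\tau$ unitary, and put $x=\langle\lambda,\hat\alpha\rangle$.

(a) If $\chi_{\tau,\alpha}\ne1$, then $J$ is holomorphic in $\lambda$ near $X_{\mathbb R}$. If $\chi_{\tau,\alpha}=1$, then $xJ$ is holomorphic near $X_{\mathbb R}$, and on $x=0$ it is induced by a fixed isomorphism $\tau\to s\tau$.

(b) The composite $J'J$ is a nonzero constant times $c_\alpha(\sigma)c_\alpha(s\sigma)$.

Part (b) is known for $p\nmid n$ [GoS] and for $4\nmid n$ [Sz]; see also [Ta]. The idea of averaging linear Plancherel measures is Szpruch's. We give a local proof valid for all $n$ and $p$.

*Proof.* By induction in stages we may assume that $G$ has semisimple rank one. On $F^{\times m}$ the map $t\mapsto\sigma(h(t))$ is a scalar character. Extend it to a character $\theta$ of $F^\times$, so that $\theta^m=\chi_{\sigma,\alpha}$. As $\lambda$ varies we let $\theta$ vary by $|\cdot|^{x/m}$. Then
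$$r(t)=\theta(t)^{-1}\sigma(h(t))$$
is independent of $\lambda$, and it is a function on $A=F^\times/F^{\times m}$.

By (2.1), $r(t)r(a)=b(t,a)r(ta)$, where $b(t,a)=(t,a)^{Q(\alpha^\vee)}$ is a perfect pairing on $A$. Expand over the characters $\eta$ of $A$:
$$r(t)=\sum_\eta r_\eta\,\eta(t),\qquad r(t)^{-1}=\sum_\eta r'_\eta\,\eta(t)^{-1}.$$
Fourier inversion gives
$$r'_\eta r_\eta=|A|^{-2}\sum_{t,a\in A}b(t,a)^{-1}r(a)\eta(a)^{-1}=|A|^{-1}.\tag{4.1}$$

(a) We have $w^{-1}u(1/t)=u(-t)h(t)v(t)$. For small $t$, the integrand of $Jf(g)$ is therefore $\sigma(h(t))f(g)\,d^\times t$. So $Jf(g)$ is the sum of an entire function and
$$(1-q^{-1})\sum_{\theta\eta\text{ unramified}}L(0,\theta\eta)\,r_\eta f(g).$$
A pole requires $\theta\eta=1$ for some $\eta$, that is, $\chi_{\sigma,\alpha}=1$. The pole is then simple and $\eta$ is unique. The residue is a nonzero constant times $f\mapsto r_\eta\circ f$. Since it takes values in $I(s\sigma)$, the operator $r_\eta$ intertwines $\tau$ with $s\tau$. It is invertible by (4.1).

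(b) For generic $\lambda$ we have $s\sigma\not\cong\sigma$, so $J'J$ is a scalar $j$. Put $\Psi_f(y)=f(w^{-1}u(y))$ and $\Psi'_{f'}(y)=f'(wu(y))$. The identity $v(-1/t)=u(-t)w_\alpha(t)u(-t)$ gives, in the respective domains of convergence,
$$\Psi'_{Jf}(y)=\int\sigma(h(t)w^2)\,\Psi_f(y-t)\,d^\times t,\qquad \Psi_{J'f'}(y)=\int\sigma(h(t)w^2)^{-1}\,\Psi'_{f'}(y+t)\,d^\times t .$$

Let $\psi$ be an additive character of conductor $\mathfrak o$, and let $a\in F^\times$. Define $\Lambda_a(f)=\int\Psi_f(y)\psi(ay)\,dy$, and define $\Lambda'_a$ similarly. These integrals stabilize on large balls, by the computation in (a). We claim that
$$\Lambda'_aJ=\mathcal G(a)\,\sigma(w^2)\,\Lambda_a,\qquad\Lambda_aJ'=\sigma(w^2)^{-1}\,\mathcal G'(a)\,\Lambda'_a,$$
where
$$\mathcal G(a)=\int\sigma(h(t))\psi(at)\,d^\times t,\qquad\mathcal G'(a)=\int\sigma(h(t))^{-1}\psi(-at)\,d^\times t .$$
For functions supported in the open Bruhat cell, the claim is Fubini's theorem. The group $u(F)$ acts trivially on the quotient by these functions, whereas both sides transform under a nontrivial character of $u(F)$. So the claim holds for all functions, and it continues meromorphically.

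Since $\Lambda_a$ is surjective, $j=\mathcal G'(a)\mathcal G(a)$ for every $a$. Put $g(\theta)=\int\theta(t)\psi(t)\,d^\times t$ and $g'(\theta)=\int\theta(t)^{-1}\psi(-t)\,d^\times t$. Then
$$\mathcal G(a)=\sum_\eta r_\eta\,g(\theta\eta)\,(\theta\eta)(a)^{-1},\qquad\mathcal G'(a)=\sum_\eta r'_\eta\,g'(\theta\eta)\,(\theta\eta)(a).$$
Averaging over $a\in A$ and using (4.1), we obtain
$$|A|\,j=\sum_\eta g(\theta\eta)g'(\theta\eta).$$

Write $\mathfrak f$ for the conductor exponent. The usual evaluation of Gauss sums gives
$$g(\theta)g'(\theta)=\begin{cases}q^{-\mathfrak f(\theta)}&\text{if }\theta\text{ is ramified},\\[1mm] \dfrac{(1-q^{-1}z)(1-q^{-1}z^{-1})}{(1-z)(1-z^{-1})}=\dfrac1q+\dfrac{(1-q^{-1})^2}{(1-z)(1-z^{-1})}&\text{if }\theta\text{ is unramified and }z=\theta(\varpi).\end{cases}$$
If $\chi_{\sigma,\alpha}$ is ramified, then so is every $\theta\eta$. Hence $j$ is a positive constant, as required.

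Otherwise we may choose $\theta$ unramified. Expanding in powers of $z$ shows that
$$\sum_{\zeta^m=1}\frac1{(1-\zeta z)(1-\zeta^{-1}z^{-1})}=\frac{m^2}{(1-z^m)(1-z^{-m})}.$$
For $k\ge1$, the number of $\eta$ with $\mathfrak f(\eta)\le k$ is $m\cdot\#\{y\in\mathfrak o/\varpi^k:y^m=1\}$. Consequently
$$\sum_\eta q^{-\max(\mathfrak f(\eta),1)}=(1-q^{-1})\sum_{k\ge1}q^{-k}\,\#\{\eta:\mathfrak f(\eta)\le k\}=m(1-q^{-1})\int_{\mathfrak o}\operatorname{val}(y^m-1)\,dy=\frac{m^2}q .$$
The last step uses that $y^m-1$ splits into $m$ linear factors over $\mathfrak o$, each of which contributes $1/(q-1)$. Therefore
$$|A|\,j=m^2\Big(\frac1q+\frac{(1-q^{-1})^2}{(1-z^m)(1-z^{-m})}\Big)=m^2c_\alpha(\sigma)c_\alpha(s\sigma).\qquad∎$$

## 5. Proof of Theorem B

For $\tau'\in W\tau$ put $\Phi_{\tau'}=\{\alpha:\chi_{\tau',\alpha}=1\}$. By §2.2 we have $\Phi_{w\tau}=w\Phi_\tau$, and the roots of $H$ are the $\hat\alpha$ with $\alpha\in\Phi_\tau$. By (2.3), $W(H)$ fixes $\varphi_\tau$, and hence fixes $\tau$.

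### 5.1. Intertwining operators

Choose representatives of $W$ in the finite group generated by the $w_\alpha$. Choose a model of each $\tau'\in W\tau$, and isomorphisms from its conjugates to the chosen models. The standard intertwining integrals then give meromorphic families
$$J_w(\lambda):I(\tau'_\lambda)\to I\big((w\tau')_{w\lambda}\big).$$
Write $\sim$ for equality up to a nonzero constant, which may depend on $\tau'$ but not on $\lambda$. Fubini's theorem gives $J_wJ_{w'}\sim J_{ww'}$ when the lengths add. Put
$$\mathcal N_w=J_w\prod_{\alpha>0,\ w\alpha<0}c_\alpha(\tau'_\lambda)^{-1}.$$
By Lemma 4.1(b), $\mathcal N_s\mathcal N_s\sim1$ for simple $s$. Hence
$$\mathcal N_w\mathcal N_{w'}\sim\mathcal N_{ww'}\qquad\text{for all }w,w'\in W.\tag{5.1}$$

For a simple reflection $s=s_\alpha$ and $x=\langle\lambda,\hat\alpha\rangle$, Lemma 4.1 leaves two cases.

* **(i)** If $\alpha\notin\Phi_{\tau'}$, then $c_\alpha$ and $\mathcal N_s$ are holomorphic and invertible near $X_{\mathbb R}$.
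* **(ii)** If $\alpha\in\Phi_{\tau'}$, then $s\tau'=\tau'$, and $c_\alpha$ is $(x+1)/x$ times a unit near $X_{\mathbb R}$. We rescale $\mathcal N_s$ by a constant so that it is the identity on $x=0$.

In particular, every $\mathcal N_w$ is holomorphic and invertible at $\lambda=0$.

### 5.2. A projective generator

Let $\Omega=W\cdot\tau_\nu$. For $\sigma=\tau'_{\nu'}\in\Omega$, let $R_\sigma$ be the completed local ring of $X_{\mathbb C}$ at $\nu'$. Let $t\in T$ act on $R_\sigma$ by multiplication by the function $\lambda\mapsto|t|^\lambda$. Put
$$R=\prod_{\sigma\in\Omega}R_\sigma,\qquad P=\bigoplus_{\sigma\in\Omega}I(\tau'\otimes R_\sigma).$$
Let $e_\sigma\in R$ be the primitive idempotents, and let $K$ be the total ring of fractions of $R$.

The ring $Z=R^W$ is complete, local and Noetherian, and $R$ is finite over it. Let $\mathfrak m$ be its maximal ideal, and put
$$P_k=P/\mathfrak m^kP,\qquad\mathcal A=\operatorname{End}_{Z[\tilde G]}(P).$$

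The operators $J_w$ and $\mathcal N_w$ act on $P\otimes_RK$, and $J_wf=w(f)J_w$ for $f\in K$. Define $\mathcal T_s$ on the summand indexed by $\sigma$ by
$$\mathcal T_s=\begin{cases}\mathcal N_s&\text{in case (i)},\\ \mathcal N_s\,\dfrac{x+1}x+\dfrac1x=\mathcal N_s-\dfrac1x(\mathcal N_s-1)&\text{in case (ii)}.\end{cases}$$
Then $\mathcal T_s\in\mathcal A$. In case (ii) with $x(\nu')\ne0$, this follows from the first formula, whose first term is $J_s$ times a unit. If $x(\nu')=0$, it follows from the second formula, because $\mathcal N_s-1$ then takes values in $xP$.

Choose a reduced word for each $w$, and let $\mathcal T_w$ be the corresponding product. Since $\mathcal T_s\in R^\times J_s+K$, we have
$$\mathcal T_w\in R^\times J_w+\sum_{\ell(v)<\ell(w)}KJ_v.\tag{5.2}$$

**Lemma 5.1.** We have $\mathcal A=\bigoplus_wR\,\mathcal T_w$. The functor
$$\mathcal M(\pi)=\varinjlim_k\operatorname{Hom}_{\tilde G}(P_k,\pi)$$
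is an equivalence from the first category in Theorem B to the category of finite-dimensional right $\mathcal A$-modules. The dimension of $\mathcal M(\pi)e_\sigma$ is the multiplicity of $\sigma$ in $r_{\bar B}\pi$.

*Proof.* The functor $L\mapsto\tau'\otimes L$ identifies finite-length $R_\sigma$-modules with finite-length $\tilde T$-modules all of whose composition factors are $\sigma$. To see this, note that the centre of $\tilde T$ acts on such a module by a character times a unipotent action. The unipotent action is trivial on compact subgroups. Its logarithm is thus defined on a finite-index sublattice of $T/T(\mathfrak o)\cong Y$, and extends uniquely to $Y$. After untwisting by this extension, the finite-index centre acts by scalars, so the module is a multiple of $\sigma$.

By (P1), $\mathcal M$ is therefore exact and the multiplicity formula holds. By (P2), $\mathcal M$ kills no nonzero object, and
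$$\dim\mathcal M(P_k)=|W|\dim(R/\mathfrak m^kR).\tag{5.3}$$

We claim that the natural map
$$\bigoplus_w(R/\mathfrak m^kR)\,\mathcal T_w\longrightarrow\mathcal M(P_k)$$
is injective. Suppose that $\sum r_w\mathcal T_w$ maps $P$ into $\mathfrak m^kP$. Discard the terms with $r_w\in\mathfrak m^kR$. If any remain, choose $w$ of maximal length among them.

Consider sections $f$ supported over the open set
$$Bw^{-1}B\ \cup\bigcup_{\ell(v)>\ell(w)}BvB .$$
For $v\ne w$ with $\ell(v)\le\ell(w)$, we have $(J_vf)(1)=0$, because the integrand vanishes. The integral $(J_wf)(1)$ has compact support. At each closed point of $\operatorname{Spec}R$ it takes all values as $f$ varies. By Nakayama's lemma, these values generate $\bigoplus_\sigma\tau'\otimes R_\sigma$. Now (5.2) gives $r_w\in\mathfrak m^kR$, a contradiction.

By (5.3) the map is bijective. Passing to the limit in $k$ gives $\mathcal A=\bigoplus R\,\mathcal T_w$ and $\mathcal M(P_k)=\mathcal A/\mathfrak m^k\mathcal A$. In particular,
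$$\operatorname{Hom}_{\tilde G}(P_k,\pi)=\operatorname{Hom}_{\mathcal A}(\mathcal M(P_k),\mathcal M(\pi)).$$
Since $\mathcal M$ is exact and kills no nonzero object, every $\pi$ has a presentation by finite sums of the $P_k$. Every finite-dimensional $\mathcal A$-module has a presentation by finite sums of the $\mathcal A/\mathfrak m^k\mathcal A$. The equivalence follows. ∎

### 5.3. The graded Hecke algebra

Let $e_{[\tau']}$ be the sum of the $e_\sigma$ for which $\sigma$ has unitary part $\tau'$, and put $e=e_{[\tau]}$. Let
$$W^\tau=\{w\in W:w\Phi_\tau^+\subset\Phi^+\}.$$
Then $W=W^\tau W(H)$ and $\Gamma=W^\tau\cap W_\tau$. The dominant chamber of $\Phi_\tau^+$ in $Y_{\mathbb R}$ is
$$\mathcal C_\tau=\bigcup_{w\in W^\tau}w^{-1}\mathcal C.\tag{5.4}$$

If $w\in W^\tau$, then every step of a reduced word for $w$, starting from $\tau$, is of type (i). So $\mathcal N_w$ is an isomorphism $eP\to e_{[w\tau]}P$. Thus $\mathcal A$ is a matrix algebra over $e\mathcal Ae$, and $L\mapsto Le$ is a Morita equivalence.

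Let $\beta$ be simple in $\Phi_\tau^+$. Some chamber in (5.4) has a facet on the wall of $\beta$. So there is a $w\in W^\tau$ for which $\alpha=w\beta$ is simple in $\Phi^+$. By (5.1), $\mathcal N_{s_\beta}\sim\mathcal N_w^{-1}\mathcal N_{s_\alpha}\mathcal N_w$ on the family $I(\tau_\lambda)$. Its value at $\lambda=0$ is therefore scalar.

We can thus normalize $\mathcal N_v$ on this family by $\mathcal N_v(0)=1$, for every $v\in W(H)$. Evaluating the constants in (5.1) at $\lambda=0$ gives
$$\mathcal N_v\mathcal N_{v'}=\mathcal N_{vv'},\qquad\mathcal N_\gamma\mathcal N_v\mathcal N_\gamma^{-1}=\mathcal N_{\gamma v\gamma^{-1}}\qquad(v,v'\in W(H),\ \gamma\in\Gamma).$$
Define $c$ by $\mathcal N_\gamma\mathcal N_{\gamma'}=c(\gamma,\gamma')\mathcal N_{\gamma\gamma'}$. It is a cocycle that does not depend on $\nu$.

With $w$ and $\alpha$ as above, put
$$t_{s_\beta}=\mathcal N_w^{-1}\mathcal T_{s_\alpha}\mathcal N_we=\big((1-\hat\beta^{-1})\mathcal N_{s_\beta}+\hat\beta^{-1}\big)e,\qquad t_\gamma=\mathcal N_\gamma e.$$
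These elements lie in $e\mathcal Ae$. The formulas are those of Lusztig's embedding of the graded Hecke algebra in the crossed product $\mathbb C(X_{\mathbb C})\rtimes W(H)$ [L1, §5]. They therefore define a homomorphism
$$\bigoplus_{w\in W_\tau}eR\,t_w\longrightarrow e\mathcal Ae,\tag{5.5}$$
whose source is the completion of $\mathbb H_{\tau,c}$ at the central character $W_\tau\nu$.

The map (5.5) is injective. Indeed, the $t_w$ are triangular in the $\mathcal N_we$, with invertible diagonal coefficients in $eK$. The $\mathcal N_w$ are independent over $K$, by Lemma 5.1 and (5.2).

For surjectivity, choose $w_{\tau'}\in W^\tau$ with $w_{\tau'}\tau=\tau'$, taking $w_\tau=1$. The algebra $\mathcal A$ is generated by $R$ and the $\mathcal T_se_{[\tau']}$. So $e\mathcal Ae$ is generated by $eR$ and the elements
$$\mathcal N_{w_{s\tau'}}^{-1}\,\mathcal T_s\,\mathcal N_{w_{\tau'}}e .$$
In case (i), the element $\gamma=w_{s\tau'}^{-1}sw_{\tau'}$ fixes $\tau$ and preserves $\Phi_\tau^+$, and this generator is a multiple of $t_\gamma$. In case (ii), the root $\beta=w_{\tau'}^{-1}\alpha$ is simple in $\Phi_\tau^+$, and this generator is $t_{s_\beta}$.

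So (5.5) is an isomorphism, and $\pi\mapsto\mathcal M(\pi)e$ is the required equivalence.

### 5.4. Temperedness

By Lemma 5.1 and the isomorphisms $\mathcal N_w$, the real exponents of $r_{\bar B}\pi$ are the $w\nu'$, where $w\in W^\tau$ and $\nu'$ is a weight of $\mathcal M(\pi)e$. Now (P3) and (5.4) give two criteria for irreducible $\pi$.

* The representation $\pi$ is tempered if and only if all weights of $\mathcal M(\pi)e$ are $\le0$ on $\mathcal C_\tau$. This is the definition of a tempered module.
* It is square-integrable modulo the centre if and only if $\Phi_\tau$ has the same rank as $\Phi$ and $\mathcal M(\pi)e$ is a discrete series module. This means a tempered module whose weights are negative on every $y\in\mathcal C_\tau$ not annihilated by $\Phi_\tau$.

The rank condition is necessary because otherwise $\mathcal C_\tau$ contains a noncentral line.

### 5.5. A nontrivial cocycle

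Take $n=2$ and $G=\mathrm{GL}_2(F)^2$. Consider the cover of $F^\times\times F^\times$ with cocycle $((a,b),(a',b'))\mapsto(a,b')$, and pull it back to $G$ by the two determinants. Let $\Theta$ be an irreducible unitary genuine representation of the cover of $F^\times\times F^\times$. Choose $a_1,a_2$ with Hilbert symbol $(a_1,a_2)=-1$, and put $\eta_i=(a_i,\cdot)$. Let
$$\tau=(1\boxtimes\eta_1\boxtimes1\boxtimes\eta_2)\otimes(\Theta\circ\det).$$

Then $\chi_{\tau,\alpha_i}=\eta_i\ne1$, so $\Phi_\tau$ is empty. Hence $\mathcal M(I(\tau))e$ is the regular module of $\mathbb C[\Gamma,c]$, on which polynomials act through their value at $0$. Thus $\operatorname{End}I(\tau)\cong\mathbb C[\Gamma,c]$.

On the other hand, $I(\tau)=(\pi_1\boxtimes\pi_2)\otimes(\Theta\circ\det)$, where $\pi_i=I(1\boxtimes\eta_i)$. Choose isomorphisms $A_i:\pi_i\to\pi_i\otimes(\eta_i\circ\det)$. The operators $A_1\otimes\Theta(1,a_1)$ and $A_2\otimes\Theta(a_2,1)$ commute with $\tilde G$ and anticommute with each other. Since $\Gamma\subset W$ is abelian, the class of $c$ is nontrivial. This completes the proof of Theorem B. ∎

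## 6. Proof of Theorem A over a p-adic field

We use the following consequence of the Kazhdan–Lusztig classification ([KL] with [L1], or [L2]). It concerns the equal-parameter graded Hecke algebra $\mathbb H(H)$ of the connected group $H$.

**(KL)** An element $\nu\in X_{\mathbb R}$ is the central character of a simple tempered $\mathbb H(H)$-module if and only if there is an $\mathfrak{sl}_2$-triple $(N,2\nu,N^-)$ in $\operatorname{Lie}H$. Such a module is a discrete series module if and only if $N$ is distinguished in $\operatorname{Lie}H$.

The same statement holds for $\mathbb H_{\tau,c}$. By Clifford theory, a simple $\mathbb H_{\tau,c}$-module restricts to a sum of $\Gamma$-conjugates of one simple $\mathbb H(H)$-module, and every simple $\mathbb H(H)$-module occurs in this way. Moreover, $\Gamma$ preserves $\mathcal C_\tau$ and is represented in $Z_{\hat G}(\varphi_\tau)$.

**Existence and uniqueness.** Let $\pi$ be a tempered subquotient of $I(\tau_\nu)$, with $\tau$ unitary and $\nu$ real. The pair $(\tau,\nu)$ is unique up to $W$. Theorem B and (KL) give a triple $(N,2\nu,N^-)$ centralized by $\varphi_\tau$. Define
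$$\mathcal L(\pi)=(\varphi_\tau|\cdot|^\nu,\,N).$$
This is a tempered parameter with Weil part $\varphi_{\tau_\nu}$.

Up to conjugacy it is the only such parameter. Indeed, suppose $\varphi_\tau|\cdot|^\nu=\varphi_b|\cdot|^{h/2}$ as in §2.3. Polar decomposition at a Frobenius element gives $h=2\nu$, and hence $\varphi_b=\varphi_\tau$. By the Kostant–Malcev theorem, two triples in $\operatorname{Lie}H$ with the same $h$ are conjugate under $Z_H(h)$, which centralizes $\varphi_{\tau_\nu}$.

So the definition is independent of choices and is forced by (1) and (2). It satisfies the first half of (3), because tempered induction preserves temperedness and cuspidal support. The core characters of $\pi$ and $\mathcal L(\pi)$ agree, since both are restrictions of the central character of $\tau_\nu$.

The parameter is discrete exactly when the centralizer of the triple in $H$ has identity component $Z(\hat G)^\circ$. This says that $\Phi_\tau$ has full rank and $N$ is distinguished. By §5.4 and (KL), that holds exactly when $\pi$ is square-integrable modulo the centre. Now §2.4 gives the unique family satisfying (1)–(3).

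**Fibres.** By §2.3, $\mathcal L(\pi)$ determines the orbit $W\sigma$ for which $\pi$ occurs in $I(\sigma)$. So the fibres are finite by (P2). More precisely, Theorem B identifies the fibre of a tempered parameter $(\varphi_{\tau_\nu},N)$ with the set of simple tempered $\mathbb H_{\tau,c}$-modules of central character $W_\tau\nu$. By §2.4, every other fibre is in bijection with a tempered fibre for a Levi subgroup.

**Image.** One inclusion in (5) is property (1). Conversely, let $(\varphi,N)$ be a parameter with $\varphi$ conjugate to $\varphi_\sigma$. By §2.4 we may write it as $(\varphi_0|\cdot|^\mu,N)$, with $(\varphi_0,N)$ tempered for a standard Levi subgroup $M$.

The centralizer of $\varphi$ has maximal rank in $\hat G$ and contains $Z(\hat M)^\circ$. So it contains a maximal torus of $\hat M$. After conjugating in $\hat M$, we may assume that $\varphi$ takes values in $E$. Then $\varphi=\varphi_{w\sigma}$ for some $w\in W$, by §2.3. Hence $\varphi_0=\varphi_{\tau_\nu}$ for some unitary $\tau$ and real $\nu$.

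Since $(\varphi_0,N)$ is tempered, there is a triple $(N,2\nu,N^-)$ in $\operatorname{Lie}Z_{\hat M}(\varphi_\tau)$. Theorem B for $\tilde M$ and (KL) give a tempered $\pi_0\in\Pi(\tilde M)$ with $\mathcal L(\pi_0)=(\varphi_0,N)$. The Langlands quotient attached to $(M,\pi_0,\mu)$ has parameter $(\varphi,N)$. This proves (5) and completes the proof of Theorem A. ∎
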